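# Closed Willmore surfaces in Riemannian three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian 3-manifold contains a complete totally umbilic surface or a closed Willmore surface with at most one branch point. In particular, such a closed Willmore surface exists for an open dense set of metrics on every closed 3-manifold. It also exists for every metric of positive sectional curvature. We show that the infimum of the Willmore energy of tori in a Riemannian 3-sphere is at most $2\pi^2$, with equality only for conformally round metrics. Under explicit curvature pinching we obtain smooth embedded minimizers of any prescribed positive genus.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian 3-manifold and $f:\Sigma\to M$ an immersed surface. Write $A$ for the second fundamental form, $H=\operatorname{tr}A$, $A^\circ$ for the traceless part, and $\bar K$ for the sectional curvature of $M$ on the tangent plane. Put
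$$E(f)=\frac12\int_\Sigma|A^\circ|^2\,d\mu,\qquad W(f)=\int_\Sigma\Big(\frac{H^2}{4}+\bar K\Big)d\mu .$$
The Gauss equation
$$K=\bar K+\tfrac14H^2-\tfrac12|A^\circ|^2\tag{1.1}$$
gives $W=E+2\pi\chi(\Sigma)$ for closed $\Sigma$. Both functionals are conformally invariant. Their critical points are the *Willmore surfaces*.

Most 3-manifolds contain no totally umbilic surface; the non-round Berger spheres are examples [ST]. Carlotto and Mondino [CM] asked whether critical points of $E$ exist in their place. They found Willmore spheres for metrics $g_{\rm round}+\varepsilon h$ on $S^3$, with $h$ analytic or nondegenerate and $\varepsilon$ small.

### Previous results

In $\mathbb R^3$, the infimum $\beta_\gamma$ of $W$ over closed orientable surfaces of genus $\gamma$ is attained (Simon [Si], Bauer–Kuwert [BK]), and $\beta_1=2\pi^2$ (Marques–Neves [MN]).

To my knowledge, unconstrained Willmore surfaces in 3-manifolds that are not conformally flat have been obtained only by perturbation [Mo, CM] or in special ambient spaces (for example [Ro]). The existence theorems for general manifolds concern area-constrained surfaces [LM, IMM, MR, CL] or other functionals, such as $\int|A|^2$ and $\int(H^2+1)$ [KMS, MR]. Michelat and Mondino [MM] proved energy quantization as a first step towards a min-max theory. I was unable to consult the very recent preprint [Me] on Willmore minimizers under positive Ricci curvature.

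### New results

Let $\beta(M)$ be the infimum of $W$ over smooth immersions into $M$ of closed connected surfaces with $\chi\in\{0,1\}$, that is, of the torus, the Klein bottle and $\mathbb{RP}^2$. Let $\beta_\gamma(M)$ be the infimum over immersions of the closed orientable surface of genus $\gamma$.

**Theorem A.** *Every closed Riemannian 3-manifold contains a complete immersed totally umbilic surface, or a closed Willmore surface with at most one branch point.*

*More precisely, suppose that $M$ is not locally conformally flat. Suppose also that $M$ either contains no complete noncompact immersed totally umbilic surface or has positive sectional curvature. Then there is a closed surface $f:S\to M$ with $W(f)=\beta(M)<2\pi^2$, of one of the following kinds.*

1. *A smooth immersed Willmore torus, Klein bottle or projective plane.*
2. *A smooth immersed Willmore sphere that is not embedded.*
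3. *A torus, Klein bottle or projective plane that is a smooth Willmore immersion except at one branch point, of multiplicity $3$. There $f$ is $C^{1,\alpha}$ and its unit normal is $C^\alpha$, for all $\alpha<1$. Moreover $W(\Phi\circ f)\ge W(f)$ for every diffeomorphism $\Phi$ of $M$, so $f$ is also stationary under variations that move the branch point.*

*On every closed 3-manifold these hypotheses hold for an open dense set of smooth metrics.*

A locally conformally flat manifold contains small totally umbilic spheres, so the first sentence follows from the precise statement.

**Theorem B.** *For every $\gamma\ge1$ we have $\beta_\gamma(M)\le\beta_\gamma$, with strict inequality unless $M$ is locally conformally flat. If $M$ is simply connected, equality holds if and only if $M$ is conformal to the round $S^3$.*

**Theorem C.** *Let $M$ be simply connected, with sectional curvature in $[\delta,1]$.*

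(a) *If $\delta\ge\pi/6$, then $M$ contains a smooth immersed closed Willmore surface.*

(b) *If $\gamma\ge1$ and $\delta\ge\beta_\gamma/8\pi$, then $\beta_\gamma(M)$ is attained by a smooth embedded surface of genus $\gamma$.*

Here $\beta_\gamma/8\pi<1$ for every $\gamma$. For example, every $\frac\pi4$-pinched 3-sphere contains an embedded Willmore torus.

I do not exclude the branch point in general, and I do not prove that a Willmore *sphere* always exists. Existence of a closed Willmore surface also remains open for those metrics, not of positive curvature, that carry a complete noncompact umbilic surface.

### Method

Minimizing among spheres is useless, because small spheres have $E\to0$. We minimize in higher topology instead.

- The Cotton tensor pushes the energy strictly below its Euclidean value and so prevents collapse (§3). This parallels Aubin's use of the Weyl tensor in the Yamabe problem [Au].
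- Unbounded area produces a complete umbilic surface (§4). This is the conformal counterpart of a theorem of Bangert and Kuwert [BaK] on $\int|A|^2$.
- There is no Li–Yau inequality in a general manifold, so a handle may pinch off. The limit is then a sphere with a double point, where the two sheets could exert a force on each other. We show that this force vanishes (§6), using a logarithmic gain in the spirit of the catenoid estimate [KMN].

## 2. Preliminaries

Embed $M$ isometrically in $\mathbb R^N$, and let $B$ be the second fundamental form of a surface in $\mathbb R^N$. Then $|A|^2\le|B|^2\le|A|^2+C$. By (1.1),
$$|A|^2=2|A^\circ|^2+2(K-\bar K).\tag{2.1}$$
So bounds on $E$ and on the area of a closed connected surface bound $\int|B|^2$. The Willmore equation has the form
$$\Delta H+|A^\circ|^2H=\mathcal R,\qquad|\mathcal R|\le C(1+|A|),\tag{2.2}$$
where $\mathcal R$ is a sum of contractions of $\mathrm{Rm}\otimes A$ and $\nabla\mathrm{Rm}$ with the unit normal $\nu$.

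A subscript $0$ refers to the Euclidean metric $g_0$. For a piece of surface in a normal coordinate ball of small radius $\rho$,
$$|W-W_0|+|E-E_0|\le C\rho\int|A|^2+C\,\mathrm{Area},\tag{2.3}$$
where $A$ may be taken in either metric. We fix a smooth function $\eta$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$.

A *weak immersion* is a map in $W^{2,2}_{\rm loc}\cap W^{1,\infty}_{\rm loc}$ whose induced metric is locally uniformly positive definite. If it is conformal, we write the metric as $e^{2u}|dz|^2$. Then $\Delta_z f=e^{2u}\operatorname{tr}B$. We use the following known results, where $D$ is the unit disc.

**(F1)** ([MS]; [KL, Cor. 2.4]) If a weak conformal immersion of $D$ has $\int|B|^2\le1$, then $u$ is the sum of a harmonic function and a function bounded by $C\int|B|^2$.

**(F2)** ([KL, Thm. 3.1] and its proof) A weak conformal immersion of $D\setminus\{0\}$ with finite area and finite $\int|B|^2$ extends to a $W^{2,2}$ map near $0$. There is an integer $m\ge1$, the *multiplicity*, such that $u-(m-1)\log|z|$ is continuous. The area density there is $m$. Every sequence $r\to0$ has a subsequence along which $r^{-m}(f(rz)-f(0))$ converges weakly in $W^{2,2}_{\rm loc}(\mathbb C\setminus\{0\})$ to $cz^m$, $c>0$, in some 2-plane. A map with finitely many such points is called a *branched conformal immersion*.

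**(F3)** ([KL, §2]) A weak immersion of a closed surface is a limit of smooth immersions, with convergence of $W$ and $E$. (Mollify and project to $M$.)

**(F4)** ([MR], the regularity theorem and the remarks following it) A weak conformal immersion that is critical for $W$ under compactly supported variations is smooth. In particular this applies when $A^\circ=0$.

**(F5)** ([Si, BK, MN, LY]) For $\gamma\ge1$, $\beta_\gamma$ is attained by a smooth embedded surface, and
$$2\pi^2=\beta_1\le\beta_\gamma<8\pi,\qquad\beta_{\gamma+\gamma'}\le\beta_\gamma+\beta_{\gamma'}-4\pi .$$
In $\mathbb R^3$, Klein bottles have $W_0\ge8\pi$ and projective planes have $W_0\ge12\pi$. A closed connected surface in $\mathbb R^N$ satisfies $\operatorname{diam}^2\le C\,\mathrm{Area}\int|B|^2$.

The diameter bound and (2.3) give the following for immersions $f_k$ of a fixed closed connected surface $\Sigma$:
$$\mathrm{Area}(f_k)\to0\quad\Longrightarrow\quad\liminf W(f_k)\ge\inf\{W_0(F):F:\Sigma\to\mathbb R^3\}.\tag{2.4}$$

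**Lemma 2.1 (splicing).** *Let $\mathcal A=\{\frac12<|z|<4\}$. Let weak immersions $F_k:\mathcal A\to\mathbb R^3$ converge in $W^{2,2}_{\rm loc}$ to a smooth immersion $F$ into a plane. Then there are circles $|z|=\rho_k\in(1,2)$ on which $F_k-F$ and $dF_k-dF$ tend to zero in $W^{1,2}$.*

*On either chosen side of this circle, $F_k$ can be changed so that it remains a weak immersion and equals $F$ near that end of $\mathcal A$. The new part has bounded area and $\int|A_0|^2\to0$.*

*Proof.* The circles exist by Fubini's theorem. On them the Cauchy data of $F_k-F$ tend to zero in $H^2\times H^1$. By the trace theorem, these are the Cauchy data of maps $G_k\to0$ in $H^{5/2}\subset C^1$, supported within distance $\frac14$ of the circle. Use $F+G_k$ on the chosen side. ∎

The blow-ups in (F2) converge strongly in $W^{2,2}_{\rm loc}$, because their Laplacians tend to zero in $L^2_{\rm loc}$. So the lemma applies to them, in normal coordinates at $f(0)$.

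## 3. The strict inequality

A conformal change $e^{2\phi}g$ with $d\phi(p)=0$ changes the Schouten tensor at $p$ by $-\nabla^2\phi(p)$. So we can make the curvature vanish at $p$. In normal coordinates we then have
$$g=g_0+h_p+O(|x|^4),\tag{3.1}$$
where $h_p$ has homogeneous cubic coefficients. The Cotton tensor at $p$ is the linearized Cotton tensor of $h_p$.

**Proposition 3.1.** *Suppose the Cotton tensor is nonzero at $p$. Let $\Sigma\subset\mathbb R^3$ be a closed connected embedded Willmore surface other than a round sphere. Then there are $c>0$ and a Möbius image $\Sigma'\subset\mathbb R^3$ of $\Sigma$ such that, in the coordinates (3.1),*
$$W(\rho\Sigma')=W_0(\Sigma)-c\rho^3+O(\rho^4).$$

*Proof.* Let $T_\Sigma(h)$ be the derivative at $t=0$ of $E(\Sigma)$ in the metric $g_0+th$. Take $A=\nabla\nu$ and let $i,j$ be tangential indices. The variation of the Christoffel symbols gives
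$$T_\Sigma(h)=\int_\Sigma\tfrac12A^{\circ ij}\big(\partial_\nu h_{ij}-2\partial_ih_{j\nu}\big)+O(|A|^2|h|).\tag{3.2}$$
By scaling, $W(\rho\Sigma')=W_0(\Sigma)+\rho^3T_{\Sigma'}(h_p)+O(\rho^4)$. We must make $T_{\Sigma'}(h_p)$ negative.

*Step 1: algebra.* Symmetric 2-tensors with homogeneous cubic coefficients form a space $\mathcal P$ of dimension $60$. Let $\mathcal P_0$ consist of the tensors $\mathcal L_Xg_0+\phi g_0$, with $X$ homogeneous quartic and $\phi$ homogeneous cubic. Conformal Killing fields have degree at most two, so $\dim\mathcal P_0=45+10=55$.

The linearized Cotton–York tensor is an $SO(3)$-equivariant map from the 5-dimensional space $\mathcal P/\mathcal P_0$ to the traceless symmetric matrices. It is nonzero on $h_p$, and its target is irreducible of dimension 5. Hence it is an isomorphism, and the rotations of $h_p$ span $\mathcal P/\mathcal P_0$.

For a Willmore surface $\Sigma'$, the functional $T_{\Sigma'}$ vanishes on $\mathcal P_0$. So if $T_{\Sigma'}$ is nonzero on $\mathcal P$, then $T_{\Sigma'}(h_p)\ne0$ after a rotation of $\Sigma'$. Replacing $\Sigma'$ by $-\Sigma'$ reverses the sign. It therefore suffices to find one Möbius image $\Sigma'$ and one $h\in\mathcal P$ with $T_{\Sigma'}(h)\neq0$.

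*Step 2: inversion near a non-umbilic point.* Put $Z=\operatorname{diag}(1,-1,0)$. Move $\Sigma$ rigidly to a position $\Sigma_d$ in which it passes through $(0,0,d)$ with normal $e_3$ and $A^\circ=\kappa Z$, $\kappa\ne0$. For small $d>0$ it misses the origin. Let $J(x)=x/|x|^2$ and $h(y)=|y|^2y_3Z$. Then
$$J^*(g_0+th)=|x|^{-4}(g_0+t\tilde h),\qquad\tilde h=|x|^{-4}x_3\,O_xZO_x,\qquad O_x=I-\frac{2xx^T}{|x|^2}.$$
Conformal invariance gives $T_{J\Sigma_d}(h)=T_{\Sigma_d}(\tilde h)$.

The tensor $\tilde h$ is homogeneous of degree $-3$. Rescale (3.2) by $1/d$. Dominated convergence yields
$$\lim_{d\to0}d^2\,T_{\Sigma_d}(\tilde h)=\frac\kappa2\int_{\{x_3=1\}}Z^{ij}(\partial_3\tilde h_{ij}-2\partial_i\tilde h_{j3})=\frac\kappa2\,\frac{d}{dt}\Big|_{t=1}\int_{\{x_3=t\}}Z^{ij}\tilde h_{ij}.$$
On $\{x_3=1\}$ use polar coordinates and put $s=r^2/(1+r^2)$. Then
$$\operatorname{tr}(ZO_xZO_x)=2-4s+4s^2\cos^22\theta,$$
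which has angular mean $2(1+r^2)^{-2}$. By homogeneity,
$$\int_{\{x_3=t\}}Z^{ij}\tilde h_{ij}=\frac2t\int_{\mathbb R^2}(1+r^2)^{-4}=\frac{2\pi}{3t}.$$
The limit is therefore $-\pi\kappa/3\ne0$. ∎

**Proof of Theorem B.** Shrinking a Euclidean minimizer in normal coordinates gives $\beta_\gamma(M)\le\beta_\gamma$. If $M$ is not locally conformally flat, its Cotton tensor is nonzero somewhere, and Proposition 3.1 gives strict inequality. A closed simply connected locally conformally flat manifold is conformal to the round sphere, by Kuiper's theorem. There equality holds by stereographic projection. ∎

## 4. Compactness

Related compactness theorems appear in [KL, CL]. We need a version that allows unbounded area and nonorientable surfaces, and that records the energy lost.

### 4.1 Charts

For a smooth closed immersed surface in $\mathbb R^N$, let $\mathcal B_r(x)$ denote the intrinsic ball. Let $\iota(x)$ be the supremum of the radii $r$ for which there is a conformal embedding $(D_r,0)\to(\Sigma,x)$ with $|u|\le1$.

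We say that $f_k:\Sigma_k\to\mathbb R^N$ *converges* to a weak conformal immersion $f:S\to\mathbb R^N$ if there are embeddings $\psi_k$ of an exhaustion of $S$ into $\Sigma_k$ such that:

- the pulled-back conformal structures converge smoothly;
- the pulled-back metrics are locally uniformly bounded above and below;
- $f_k\circ\psi_k\rightharpoonup f$ in $W^{2,2}_{\rm loc}$.

The differentials then converge boundedly in measure. So on compact sets the area and $\int\bar K$ converge, while $\int H^2$, $\int|A^\circ|^2$ and $\int|B|^2$ are lower semicontinuous. By solving a Beltrami equation, we may take $\psi_k$ conformal on any given compact coordinate disc or annulus.

Suppose regions $\Omega_k\subset\Sigma_k$ have bounded area or bounded diameter, and that $\iota\ge c$ and $\int|B|^2\le C$ on their $c$-neighbourhoods. A maximal net gives a cover of $\Omega_k$ by boundedly many charts of fixed size. The transition maps are conformal and uniformly bi-Lipschitz, so they subconverge smoothly. In each chart $f_k$ is uniformly Lipschitz and $\Delta f_k$ is bounded in $L^2$.

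Patching the charts, as in the proof of the Cheeger–Gromov theorem, gives a convergent subsequence (after translations, if needed). Moreover $\Omega_k$ lies in the $\psi_k$-image of a fixed compact set. We apply this to increasing families of regions and take diagonal subsequences. For the family $\mathcal B_L(x_k)$, $L\to\infty$, the limit is connected and complete.

The next lemma follows the idea of Sun and Zhou [SZ], which goes back to Anderson's harmonic radius estimate.

**Lemma 4.1.** *There is $\varepsilon_0>0$ such that $\int_{\mathcal B_r(x)}|B|^2\le\varepsilon_0$ implies $\iota(x)\ge\varepsilon_0r$.*

*Proof.* Otherwise, after scaling, there are surfaces with $\int_{\mathcal B_1(x_k)}|B|^2\to0$ and $\iota(x_k)\to0$. Choose $y_k\in\mathcal B_1(x_k)$ at which $(1-\operatorname{dist}(x_k,\cdot))/\iota$ is at least half its supremum. Rescale so that $\iota(y_k)=1$. Then $\iota\ge\frac14$ on balls $\mathcal B_{L_k}(y_k)$ with $L_k\to\infty$, and $\int|B|^2\to0$ on these balls.

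A subsequence converges to a complete surface with $B=0$, that is, to a plane. Parametrize it isometrically, and take $\psi_k$ conformal on $D_4$ with $\psi_k(0)=y_k$. Then $u_k\to0$ in $L^1(D_4)$, hence uniformly on $D_2$ by (F1). So $\iota(y_k)\ge2$ for large $k$, a contradiction. ∎

Define
$$s(x)=\sup\Big\{r\le1:\int_{\mathcal B_r(x)}|B|^2\le\varepsilon_0\Big\}.$$
Then $\iota\ge\varepsilon_0s$. If $s(x)<1$, the ball $\mathcal B_{s(x)}(x)$ has $\int|B|^2=\varepsilon_0$.

We also need the classical inequality
$$|\mathcal B_r|\le\int_0^r\!\!\int_0^t\Big(2\pi+\int_{\mathcal B_\sigma}K^-\Big)d\sigma\,dt.\tag{4.1}$$
To prove it, write the metric in polar coordinates as $dt^2+j^2d\theta^2$. Up to the cut locus we have $j_t\le1+\int_0^tK^-j$. Now integrate.

### 4.2 The area bound

**Proposition 4.2.** *Suppose $M$ contains closed connected immersed surfaces $\Sigma_k$ with bounded $E$ and area tending to infinity. Then $M$ contains a complete noncompact immersed totally umbilic surface.*

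*Proof.* By (1.1), $K^-\le C+\frac12|A^\circ|^2$. So (4.1) and Gronwall's inequality give $|\mathcal B_L(x)|\le C(L)$ for all $x$ and $k$. By Fubini's theorem,
$$\int_{\Sigma_k}E(\mathcal B_L(x))\,d\mu(x)\le C(L)\,E(\Sigma_k).$$
Since the areas diverge, there are points $x_k$ and radii $L_k\to\infty$ with $E(\mathcal B_{L_k+1}(x_k))\to0$.

We claim that $s\ge c>0$ on $\mathcal B_{L_k}(x_k)$. Suppose not. Along a subsequence, the point selection of Lemma 4.1 gives points $y_k$ with $s_k=s(y_k)\to0$, and $s\ge s_k/4$ on balls
$$\mathcal B_{l_ks_k}(y_k)\subset\mathcal B_{L_k+1}(x_k),\qquad l_k\to\infty.$$
Rescale by $1/s_k$. A subsequence converges to a complete surface in $\mathbb R^3$ with $A^\circ=0$. By (F4) it is smooth, so it is a round sphere or a plane.

A compact limit would be mapped onto $\Sigma_k$ by $\psi_k$, which contradicts the divergence of the areas. So the limit is a plane. In conformal coordinates, for every test function $\phi$,
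$$\int\phi K_k\,d\mu_k=-\int u_k\Delta\phi\to0.$$
Now (2.1) gives $\int\phi|B_k|^2d\mu_k\to0$. This contradicts $\int_{\mathcal B_1(y_k)}|B_k|^2=\varepsilon_0$ and proves the claim.

By the claim, the unscaled surfaces based at $x_k$ subconverge to a complete surface in $M$ with $A^\circ=0$. It is smooth by (F4), and noncompact as before. ∎

### 4.3 Limits with bounded area

**Proposition 4.3.** *Let $f_k:\Sigma\to M$ be smooth immersions of a closed connected surface, with $E(f_k)\le C$ and $C^{-1}\le\mathrm{Area}(f_k)\le C$. After passing to a subsequence, there are a nonempty closed surface $S$, possibly disconnected, a finite set $P\subset S$, and a branched conformal immersion $f:S\to M$ with the following properties.*

*The map $f$ is unbranched off $P$; let $m_p$ be its multiplicity at $p\in P$. The surface $\Sigma$ is obtained from $S$ by removing a disc around each point of $P$ and attaching compact connected "thin pieces" $R$ along the boundary circles.*

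*For a thin piece $R$, let $P(R)\neq\emptyset$ be the set of points at which it is attached, and let $\hat R$ be $R$ capped off with discs. Put*
$$n(R)=\sum_{p\in P(R)}(m_p+1),\qquad w(R)=\lim W(f_k|_R),\qquad e(R)=\lim E(f_k|_R).$$
*Then:*

(a) *$f$ is constant on $P(R)$;*

(b) *$w(R)\ge0$ and $\lim W(f_k)\ge W(f)+\sum_Rw(R)$;*

(c) *$e(R)=w(R)+2\pi\big(n(R)-\chi(\hat R)\big)$;*

(d) *$n(R)$ is even;*

(e) *if $n(R)=2$, then $e(R)\ge\inf\{E_0(F):F:\hat R\to\mathbb R^3\}$.*

*Proof.* *Step 1: the limit.* The integrals $\int|B_k|^2$ are bounded. Successively choose sequences of points along which $s\to0$, each staying a positive distance from the earlier ones. Each uses up $\varepsilon_0$ of $\int|B_k|^2$, so the process stops.

We obtain sets $X_k$ of fixed finite cardinality. With $d_k=\min(1,\operatorname{dist}(\cdot,X_k))$, we have $s\ge c(t)>0$ on $\{d_k\ge t\}$ for every $t>0$. By (4.1),
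$$|\{d_k<t\}|\le Ct^2.\tag{4.2}$$
Apply §4.1 to the regions $\{d_k\ge t\}$. This gives a limit $f:S'\to M$, which is nonempty by the lower area bound. The functions $d_k$ subconverge to a proper function $d:S'\to(0,1]$ that also satisfies (4.2). If $S'$ has a compact component, then $S'\cong\Sigma$ and we are done.

*Step 2: the ends of $S'$.* Let $\omega$ be a weak limit of the measures $(d_k)_*(|B_k|^2\mu_k)$ on $[0,1]$. Then $\omega((0,4t])\to0$ as $t\to0$.

Suppose $t$ is small and $d(x)=2t$. Then $s(\psi_k(x))\ge t$ for large $k$. By Lemma 4.1, the component of $\{t/2<d<4t\}$ containing $x$ has area at least $ct^2$. Together with (4.2), this bounds the number of ends of $S'$. Compact subsurfaces of $S'$ embed in $\Sigma$, so $S'$ has finite topological type.

By (4.2), the logarithmic cutoff in $d_k$ between $t^2$ and $t$ has Dirichlet energy $O(1/|\log t|)$. This bound passes to the limit. So each end has zero capacity and is conformally a punctured disc. Filling in the punctures $P$ gives $S$, and (F2) extends $f$ to $S$.

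*Step 3: cutting.* Choose a conformal coordinate $z$ at each $p\in P$. By (F2) and a diagonal argument, we can choose a subsequence and radii $r_k\to0$ as follows. The maps
$$F_k(z)=r_k^{-m_p}\big(f_k\psi_k(r_kz)-f(p)\big),\qquad z\in\mathcal A,$$
are conformal and converge uniformly to $cz^{m_p}$, and their functions $u_k$ converge in $L^1$. They also have $\int_{\mathcal A}|B|^2\to0$, since $\omega((0,t])\to0$.

By (F1) the $u_k$ are locally bounded. Hence $\Delta F_k\to0$ in $L^2_{\rm loc}$, and $F_k$ converges strongly in $W^{2,2}_{\rm loc}$.

Pass to normal coordinates at $f(p)$, and cut $\Sigma$ along the circles given by Lemma 2.1. The thin pieces are the components on the inner side of these circles. Along a subsequence, their topology and attachments do not depend on $k$.

For each $t>0$ the thin pieces eventually lie in $\{d_k<t\}$. So their areas and the diameters of their images tend to zero. This gives (a) and $w(R)\ge0$. Lower semicontinuity gives the rest of (b).

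*Step 4: proof of (c).* The boundary circle at $p$ converges in $W^{2,2}$ to an $m_p$-fold round circle, and the normal along it converges uniformly. Its total geodesic curvature therefore tends to $2\pi m_p$. By Gauss–Bonnet,
$$\int_RK\to2\pi\chi(R)-2\pi\sum_{P(R)}m_p=2\pi\big(\chi(\hat R)-n(R)\big).$$
Now integrate (1.1).

*Step 5: proof of (d).* The immersion of $R$ into a coordinate ball trivializes $TR\oplus\det TR$. Along the circle at $p$, the frame $(\partial_xF_k,\partial_yF_k,\nu)$ is uniformly close to the frame of $cz^{m_p}$, which makes $m_p-1$ full turns. Passing to the coordinate $1/z$ of the capping disc changes this count by two. Since $\pi_1SO(3)=\mathbb Z_2$, we get
$$w_2(T\hat R\oplus\det T\hat R)[\hat R]\equiv n(R)\pmod 2.$$
This class equals $w_2(\hat R)+w_1(\hat R)^2$, which vanishes on every closed surface.

*Step 6: proof of (e).* If $n(R)=2$, then $R$ has one boundary circle, and $m_p=1$. By Lemma 2.1 we can continue the rescaled piece outwards by a plane. Invert in a point off the resulting surface. We obtain a weak immersion of $\hat R$ into $\mathbb R^3$ with $E_0=e(R)+o(1)$, by (2.3). Now apply (F3). ∎

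## 5. Isolated singularities

**Proposition 5.1.** *Let $f:D\to M$ be a branched conformal immersion with multiplicity $m\ge1$ at $0$. Suppose it is a smooth Willmore immersion on $D\setminus\{0\}$. Then $|A|=O(|z|^{1-m-\epsilon})$ for every $\epsilon\in(0,1)$. Consequently $f\in C^{1,\alpha}$ and $\nu\in C^\alpha$ for all $\alpha<1$.*

*Proof.* *Step 1: $|z|^m|A|\to0$.* On a Willmore surface, a bound for $|A|$ on an intrinsic ball gives an interior $C^\alpha$ bound for $A$, uniformly for the metrics $\Lambda^2g$ with $\Lambda\ge1$. Indeed, on a local graph, (2.2) is an elliptic equation for $H$ with Lipschitz coefficients and bounded right side. So $H$ is bounded in $C^{1,\alpha}$, and Schauder theory applies to the mean curvature equation.

Suppose $|z_j|^m|A|(z_j)\ge c>0$ with $z_j\to0$. On the disc $|z-z_j|\le|z_j|/2$, let $y_j$ maximize $|A|$ times the coordinate distance to the boundary. Since $e^u\asymp|z|^{m-1}$, we have $|A|\le2|A|(y_j)$ on an intrinsic ball of radius $c'/|A|(y_j)$ about $y_j$. Rescale by $|A|(y_j)$. The Hölder bound gives $\int_{D_{2|z_j|}}|A|^2\ge c''>0$, which is impossible as $j\to\infty$.

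*Step 2: the mean curvature.* Put $z=e^{-t+i\theta}$. Equation (2.2) becomes
$$(\partial_t^2+\partial_\theta^2)H=-VH+\Psi,\qquad V=|z|^2e^{2u}|A^\circ|^2.$$
Here $V\in L^1$. By Step 1, $V\to0$, $\Psi$ is bounded, and $H=o(e^{mt})$. Use the fundamental solution
$$G(t,\theta)=\frac1{2\pi}\Big(\mathbf 1_{t>0}\sum_{|n|<m}\frac{\sinh nt}{n}e^{in\theta}-\sum_{|n|\ge m}\frac{e^{-|n||t|}}{2|n|}e^{in\theta}\Big),$$
in which the term $n=0$ means $t$. It is integrable on $|t|\le1$. It is $O(e^{mt})$ for $t\le-1$ and $O(te^{(m-1)t})$ for $t\ge1$.

Let $Y_\lambda=e^{\lambda t}L^\infty(\{t>T\})$ and $\mathcal K\phi=G*(\mathbf 1_{t>T}V\phi)$. For $\lambda\in(m-1,m]$, the function $e^{-\lambda t}G$ is bounded on $|t|\ge1$. Hence
$$\|\mathcal K\|_{Y_\lambda\to Y_\lambda}\le C_\lambda\big(\|V\|_{L^1(t>T)}+\|V\|_{L^\infty(t>T)}\big).$$
Fix $\lambda=m-1+\epsilon$. Take $T$ so large that $1+\mathcal K$ is invertible on both $Y_\lambda$ and $Y_m$.

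By dominated convergence, $\mathcal KH=o(e^{mt})$. Also $G*(\mathbf 1_{t>T}\Psi)\in Y_\lambda$. So the harmonic function
$$H+\mathcal KH-G*(\mathbf 1_{t>T}\Psi)$$
is $o(e^{mt})$. By its Fourier expansion it is $O(te^{(m-1)t})$. Thus $(1+\mathcal K)H\in Y_\lambda$, and invertibility on both spaces gives $H\in Y_\lambda$. With the interior gradient estimate, we obtain
$$|H|+|z||\partial_zH|\le C|z|^{1-m-\epsilon}.$$

*Step 3: the traceless part.* Let $Q=A(\partial_z,\partial_z)$, so that $|Q|\asymp e^{2u}|A^\circ|$. The Codazzi equation gives
$$|\partial_{\bar z}Q|\le Ce^{2u}|\partial_zH|+Ce^{3u}\le C|z|^{m-2-\epsilon}.$$
So $Q_1=z^{1-m}Q$ satisfies $|\partial_{\bar z}Q_1|\le C|z|^{-1-\epsilon}$. By Step 1, $Q_1=o(1/|z|)$. The Cauchy transform of $\partial_{\bar z}Q_1$ is $O(|z|^{-\epsilon})$. It differs from $Q_1$ by a holomorphic function with a removable singularity. Hence $Q_1=O(|z|^{-\epsilon})$, which is the required bound for $A^\circ$.

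Finally, $\Delta_z f$ and $\nabla_z\nu$ lie in $L^q$ near $0$ for every $q<\infty$. ∎

## 6. Surgery

In this section and the next, $\beta=\beta(M)$. By (F3), every weak immersion of a closed connected surface with $\chi\in\{0,1\}$ has $W\ge\beta$.

**Lemma 6.1.**

(a) *Let $S$ be closed and connected, with $\chi(S)\in\{0,1\}$. Let $f:S\to M$ be a weak immersion off one point, near which it is a branched conformal immersion of multiplicity $3$. Then $W(\Phi\circ f)\ge\beta$ for every diffeomorphism $\Phi$ of $M$.*

(b) *Let $f:S^2\to M$ be a weak immersion with $f(p)=f(q)$, $p\ne q$, that is conformal or $C^1$ near $p$ and $q$. Then $W(f)\ge\beta$.*

*Proof.* Each modification below takes place in an arbitrarily small normal coordinate ball. Each inserts pieces with bounded $\int|A_0|^2$ and with arbitrarily small area and $W_0$. By (2.3), it changes $W$ arbitrarily little.

(a) Blow-ups of $\Phi\circ f$ at the branch point converge to a linear image of $(z^3,0)$. By Lemma 2.1, we can make the surface an exact triple cover of a flat disc near that point. After a rotation and a reparametrization it is $(z^3,0)\in\mathbb C\times\mathbb R$.

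The Enneper surfaces
$$z\mapsto(z^3-3t^2\bar z,\ 3t\operatorname{Re}z^2),\qquad t>0,$$
are minimal immersions with $\int|A_0|^2=8\pi$. They converge smoothly to $(z^3,0)$ as $t\to0$. Gluing one in with a cutoff gives an unbranched weak immersion of $S$.

(b) By Lemma 2.1, we can make $f$ linear near $p$ and near $q$, keeping $f(p)=f(q)=0$. Let $L$ be the linear map at $p$. Choose a smooth path $O:\mathbb R\to SO(3)$ that is the identity on $[-1,\infty)$, and on $(-\infty,-2]$ is a fixed rotation taking the plane at $p$ to the plane at $q$.

Replace $Lz$ by $O(T^{-1}\log|z|)Lz$, with $T$ large. The new second derivatives are $O(1/(T|z|))$ and are supported in $e^{-2T}\le|z|\le e^{-T}$. So $\int|A_0|^2=O(1/T)$.

The two sheets now contain the same flat disc. Using a cutoff, replace these two discs by a catenoid with a very small waist. The result is a closed connected surface with $\chi=0$. ∎

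The next result shows that pinching a handle does no harm.

**Proposition 6.2.** *Let $f:S^2\to M$ be a weak conformal immersion with $f(p)=f(q)$, $p\ne q$, and $W(f)\le\beta$. Then $f$ is a smooth Willmore immersion of the whole sphere.*

*Proof.* By Lemma 6.1(b), $W(f)=\beta$, and $f$ is minimizing under variations supported away from $p$ and $q$. By (F4) it is smooth and Willmore there.

By Proposition 5.1, $f$ is a $C^1$ immersion. In normal coordinates at $f(p)$, each of the two sheets is the graph of a function $U$ over its tangent plane, with
$$|D^jU|\le Cr^{7/4-j},\qquad j=0,1,2,\quad r=|x|.$$
With a suitable choice of normal, the mean curvature of a graph $v$ is
$$H[v]=\alpha^{ij}D_{ij}v+b.$$
Here $\alpha^{ij}$ and $b$ are smooth functions of $(x,v,Dv)$, and $\alpha^{ij}-\delta^{ij}$ vanishes to second order at the origin.

*Step 1: the force on a sheet.* We have $H=O(|z|^{-1/4})$, and $\Delta_zH=O(|z|^{-3/4})$ by (2.2). Therefore
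$$H=a\log|z|+H_1,\qquad a\in\mathbb R,\quad H_1\in W^{2,5/2}.$$
If $a=0$, then (2.2) holds across the point. Applying Schauder estimates alternately to $\Delta_zf=e^{2u}\operatorname{tr}B$ and to (2.2) then shows that the sheet is smooth. So we must prove that $a=0$ on both sheets.

Fix a cutoff function $\zeta$ with small support, equal to $1$ near $0$. The derivative $\frac d{dt}\big|_0W(U+t\zeta)$ does not depend on $\zeta$, since the graph is Willmore away from $0$. Use $\zeta_\lambda(x)=\zeta(x/\lambda)$ and let $\lambda\to0$. Since $|x|/|z|$ has a positive limit, we get
$$\frac d{dt}\Big|_0W(U+t\zeta)=\lim_{\lambda\to0}\Big(\frac12\int H\,\Delta\zeta_\lambda\,dx+O(\lambda^{1/2})\Big)=\pi a.\tag{6.1}$$

If the two tangent planes differ, the sheets still intersect after this variation of either one. Lemma 6.1(b) then gives $a=0$ on both sheets.

Otherwise the sheets are graphs $U_\pm$ over one plane, with coefficients $a_\pm$. Adding $t\zeta$ to both keeps the double point, so $a_++a_-=0$. Label the sheets so that $a_\pm=\mp a$ with $a\ge0$. By (6.1), the sphere $\tilde f$ with sheets $\tilde U_\pm=U_\pm\pm h\zeta$ satisfies
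$$W(\tilde f)=\beta-2\pi ah+O(h^2).\tag{6.2}$$

*Step 2: bridging the gap.* For small $\tau>0$ put
$$h=\tau\log(2/\tau),\qquad\sigma=\tau^{3/4},\qquad c_\tau(r)=\tau\operatorname{arcosh}(r/\tau).$$
Replace the two sheets by the graphs
$$v_\pm=\eta(r/\sigma)\,U_\pm\pm\zeta c_\tau,\qquad r\ge\tau.$$
They join along the waist of a catenoid. We obtain a smooth immersion $f_\tau$ of a closed connected surface with $\chi=0$. We claim that
$$W(f_\tau)=W(\tilde f)+O(\tau).\tag{6.3}$$

First consider $r\ge\sigma$. There $v_\pm-\tilde U_\pm=\pm\xi$, with $\xi=\zeta(c_\tau-h)$. We have $c_\tau-h=\tau\log r+O(\tau^3r^{-2})$, with the corresponding bounds on derivatives. Hence
$$|\xi|+|D\xi|+r|D^2\xi|\le C\tau/r,\qquad|\Delta\xi|\le C(\tau+\tau^3r^{-4}).$$
Every convex combination $v$ of $v_\pm$ and $\tilde U_\pm$ satisfies
$$r+|v|+|Dv|+r|D^2v|\le C\vartheta,\qquad\vartheta=r^{3/4}+\tau/r.$$
It follows that
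$$\big|H[v_\pm]-H[\tilde U_\pm]\big|\le|\Delta\xi|+C\vartheta^2\frac{\tau}{r^2}+C\frac\tau r\le C\Big(\frac\tau r+\frac{\tau^3}{r^4}\Big).$$
The right side is bounded for $r\ge\sigma$, and $|H[\tilde U_\pm]|\le Cr^{-1/4}$. The area elements and the values of $\bar K$ differ by $O(\tau/r)$. So on $r\ge\sigma$ the two energies differ by at most
$$C\int_\sigma^1r^{-1/2}\Big(\frac\tau r+\frac{\tau^3}{r^4}\Big)r\,dr\le C\tau+C\tau^3\sigma^{-5/2}=O(\tau).$$

Next consider $r\le\sigma$. The graphs $\tilde U_\pm$ have energy $O(\sigma^{3/2})$ there. On $\sigma/2\le r\le\sigma$ we have
$$|H[v_\pm]|\le|\Delta v_\pm|+C\vartheta^3/r+C\le C\sigma^{-1/4}.$$
On $r\le\sigma/2$ the new surface is a Euclidean catenoid, so $|H|\le C(r^2|A_0|+r)\le C$. These parts have area $O(\sigma^2)$. So all contributions from $r\le\sigma$ are $O(\sigma^{3/2})=O(\tau^{9/8})$. This proves (6.3).

Combining (6.2) and (6.3) gives
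$$\beta\le W(f_\tau)\le\beta-2\pi a\,\tau\log(2/\tau)+C\tau .$$
Letting $\tau\to0$ forces $a=0$. ∎

## 7. Proof of Theorem A

By Theorem B, $0\le\beta<2\pi^2$. Take a minimizing sequence $f_k:\Sigma\to M$ of fixed topological type, with $\chi(\Sigma)\in\{0,1\}$.

The areas are bounded below, by (2.4) and (F5). They are bounded above, either by Proposition 4.2 or, in positive curvature, because $W\ge(\min\sec)\cdot\mathrm{Area}$. Apply Proposition 4.3. We obtain $W(f)\le\beta$ and
$$\sum_Re(R)\le\beta-2\pi\chi(\Sigma)<2\pi^2-2\pi\chi(\Sigma)<8\pi-2\pi\chi(\Sigma).\tag{7.1}$$
Counting Euler characteristics gives
$$\chi(\Sigma)=\chi(S)+\sum_R\big(\chi(\hat R)-2\,\#P(R)\big).\tag{7.2}$$
Also $\chi(\hat R)\ge\chi(\Sigma)\ge0$, since $R$ is a subsurface of $\Sigma$.

A piece with $n(R)=2$ is a disc. Otherwise $\hat R$ is a torus, Klein bottle or projective plane. Then Proposition 4.3(e) and (F5) give $e(R)\ge2\pi^2$, contrary to (7.1).

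Any other piece has $n(R)\ge4$, by parity. For such a piece, Proposition 4.3(b), (c) and (7.1) give
$$n(R)-\chi(\hat R)<4-\chi(\Sigma).$$
Hence $n(R)=4$ and $j:=\chi(\hat R)-\chi(\Sigma)\in\{1,2\}$. This piece has $e(R)\ge4\pi$, so there is at most one. Four cases remain.

*All pieces are discs.* Then $S\cong\Sigma$ and $f$ is unbranched. It minimizes $W$ among weak immersions, so it is smooth by (F4). This is alternative 1.

*The exceptional piece is attached at one point.* That point has multiplicity $3$, and $f$ is unbranched elsewhere. The surface $S$ is connected, and $\chi(S)=2-j\in\{0,1\}$ by (7.2). By Lemma 6.1(a), $W(f)=\beta$, and $f$ is minimizing under ambient diffeomorphisms and under variations supported away from the branch point. Now (F4) and Proposition 5.1 give alternative 3.

*The exceptional piece is attached at two points $p,q$, and $S$ is connected.* Then $f$ is unbranched and $f(p)=f(q)$. By (7.2), $\chi(S)=4-j\ge2$, so $S$ is a sphere. Proposition 6.2 gives alternative 2.

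*The exceptional piece is attached at two points, and $S=S_1\sqcup S_2$.* Again $f$ is unbranched, and $\chi(S_1)+\chi(S_2)\in\{2,3\}$. Order the components so that $\chi(S_1)\le\chi(S_2)$. Then $\chi(S_1)\in\{0,1\}$ and $\chi(S_2)\ge1$. Hence $W(f)\ge\beta+2\pi$, a contradiction.

It remains to prove genericity. Fix a point of $M$. The 7-jets of surfaces through it form a manifold of dimension $35$. The vanishing of the 5-jet of $A^\circ$ imposes $42$ conditions on such a jet together with the 6-jet of the metric.

These conditions are independent. Indeed, if the surface is $\{x_3=0\}$, then adding $x_3k_{ij}(x_1,x_2)\,dx^idx^j$ to $g$ preserves the induced metric and changes $A$ by a nonzero multiple of the arbitrary tensor $k$.

So the 6-jets of metrics that admit a totally umbilic germ through the point lie in a closed semialgebraic set of codimension at least $42-35=7>3$. By Thom's jet transversality theorem, an open dense set of metrics avoids this set at every point. Such metrics have no totally umbilic surface, even locally. In particular they are not locally conformally flat. ∎

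## 8. Pinched manifolds

We need a curved version of the Li–Yau inequality [LY, Si].

**Lemma 8.1.** *Let $M$ be simply connected, with $\frac14<\delta\le\sec\le1$. Let $f:S\to M$ be a branched conformal immersion of a closed surface. For $x\in M$, put $\theta=\sum_{f(p)=x}m_p$. Then $W(f)\ge4\pi\delta\,\theta$.*

*Proof.* By Klingenberg's theorem, the injectivity radius is at least $\pi$. Let $r=\operatorname{dist}(x,\cdot)$. Put $X=\cot(r/2)\nabla r$ for $0<r<\pi$, and $X=0$ for $r\ge\pi$. The Hessian comparison $\nabla^2r\ge\cot r\,(g-dr^2)$ gives
$$\operatorname{div}_SX\ge|X^\perp|^2-1.$$
Apply the first variation formula for area, cutting $X$ off near $r=0$ and $r=\pi$. In the limit the first cutoff contributes $4\pi\theta$ and the second contributes zero. Thus
$$4\pi\theta\le\int\big(1-|X^\perp|^2+|H||X^\perp|\big)\le\int\big(1+\tfrac14H^2\big)\le W(f)/\delta.\qquad∎$$

We also need the connected sum inequality of Bauer and Kuwert [BK] in a curved manifold. The proof uses their inversion at a non-umbilic point.

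**Lemma 8.2.** *Let $f:S\to M$ be a smooth immersion of a closed connected orientable surface of genus $\gamma_0$ that is not totally umbilic. Then for every $\gamma'\ge1$,*
$$\beta_{\gamma_0+\gamma'}(M)<W(f)+\beta_{\gamma'}-4\pi.$$

*Proof.* Choose a non-umbilic point of $f$. By a conformal change of $g$, arrange that $H=0$ there and that (3.1) holds. Near this point the surface is a graph $\kappa r^2\cos2\theta+O(r^3)$, with $\kappa>0$.

Dilate by $1/\rho$. On bounded sets the metric becomes $g_0+O(\rho^3)$ in $C^2$. The graph becomes
$$U=\rho\kappa r^2\cos2\theta+O(\rho^2).$$

Invert a Euclidean minimizer of genus $\gamma'$ at one of its non-umbilic points. The result $\Gamma$ has $W_0(\Gamma)=\beta_{\gamma'}-4\pi$. After a similarity, its end is a graph $\cos2\theta+O(1/r)$, with the corresponding bounds on derivatives.

Fix a small $\sigma>0$. Over the annulus $\Omega=\{\sigma/2\le r\le1\}$, the surface $\sigma\rho\,\Gamma$ is a graph $V=\rho\sigma\cos2\theta+O(\rho^2)$. Join it to the outer surface by the graph of
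$$\eta(r/\sigma)U+(1-\eta(r))V$$
over $\Omega$.

Put $q=\eta(r/\sigma)r^2\cos2\theta$. Then $\Delta q$ is bounded independently of $\sigma$ and is supported in $\sigma/2\le r\le\sigma$. The function $\Delta\cos2\theta=-4r^{-2}\cos2\theta$ is harmonic. Green's formula gives
$$\int_\Omega\Delta q\;\Delta\cos2\theta=-16\pi.$$
The Euclidean energy of a graph $\rho v+O(\rho^2)$ is $\frac{\rho^2}4\int(\Delta v)^2+O(\rho^3)$. So the energy of the joining graph, minus that of $V$ over $\Omega$, equals
$$\frac{\rho^2}4\big(-32\pi\kappa\sigma+O(\sigma^2)\big)+O_\sigma(\rho^3).$$

The removed and inserted pieces have bounded area and bounded $\int|A_0|^2$. On them, $W$ and $W_0$ therefore differ by $O_\sigma(\rho^3)$. Hence the connected sum has
$$W\le W(f)+\beta_{\gamma'}-4\pi-\rho^2\big(8\pi\kappa\sigma-C\sigma^2\big)+O_\sigma(\rho^3).$$
Choose $\sigma$ small, and then $\rho$ small. ∎

**Proof of Theorem C.** If $M$ is locally conformally flat, it is conformal to the round sphere, and (F5) gives both claims. Assume that it is not.

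(a) In alternative 3 of Theorem A, Lemma 8.1 would give $W(f)\ge12\pi\delta\ge2\pi^2$. So alternative 1 or 2 holds.

(b) By Theorem B,
$$\beta_\gamma(M)<\beta_\gamma\le8\pi\delta.$$
A minimizing sequence has area bounded above by positivity of the curvature, and bounded below by (2.4). Let $f:S\to M$ be the limit given by Proposition 4.3.

Since $W(f)<8\pi\delta$, Lemma 8.1 shows that $f$ is injective and unbranched. By Proposition 4.3(a), every thin piece then has $n(R)=2$. So $S$ is connected and orientable. Let $\gamma_0$ be its genus, and let $\gamma'=\gamma-\gamma_0$ be the total genus of the thin pieces.

Suppose $\gamma'>0$. By Proposition 4.3(c) and (e), a piece of genus $\gamma_R\ge1$ has $w(R)\ge\beta_{\gamma_R}-4\pi$. Part (b) of that proposition and the subadditivity in (F5) give
$$\beta_\gamma(M)\ge W(f)+\beta_{\gamma'}-4\pi.\tag{8.1}$$

If $\gamma_0=0$, then $W(f)\ge4\pi$, and (8.1) contradicts Theorem B.

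If $\gamma_0\ge1$, every smooth immersion $f'$ of $S$ has $E(f')\ge W(f')>0$, so it is not totally umbilic. Lemma 8.2 and (8.1) give $W(f)<W(f')$ for all such $f'$. By (F3), $f$ minimizes $W$ among weak immersions of $S$. By (F4) it is smooth. Taking $f'=f$ gives a contradiction.

Hence $\gamma'=0$, and $f$ is a weak minimizer of genus $\gamma$. It is smooth by (F4), and embedded because it is injective. ∎
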